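\documentclass[letterpaper]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amsthm, amssymb, hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bb}{\mathsf{b}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The Liquid Phase of the Ferroelectric Six-Vertex Model]{Gaussian Free Field Fluctuations in the Liquid Phase of the Ferroelectric Six-Vertex Model}
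\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the six-vertex model with ferroelectric ($\Delta>1$), or equivalently stochastic, weights. For all such weights, and for every slope in the region that Bukman--Shore predicted in 1995 to be liquid, we construct a translation-invariant Gibbs measure and prove that its height function converges to a Gaussian free field. The amplitude and conformal structure of the limit are given by a linear integral equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}

The local behavior of a random surface is expected to be governed by translation-invariant Gibbs measures, indexed by their slopes. For planar dimers these measures are frozen, gaseous, or liquid \cite{KOS}, and liquid ones have Gaussian free field (GFF) fluctuations \cite{K,KOS}.

The ferroelectric six-vertex model has a different phase diagram, predicted by Bukman--Shore \cite{BS}. Its weights can be taken to be the stochastic ones of Gwa--Spohn \cite{GS}. Aggarwal \cite{A1} proved that, under free exit data, the local statistics of this model have slopes on an explicit hyperbola; the corresponding Gibbs measures have Kardar--Parisi--Zhang (KPZ) fluctuations \cite{A0}. This hyperbola and its mirror image bound a lens. Building on \cite{A1}, he showed in \cite{A2} that no ergodic Gibbs measure has slope inside the lens, and that the KPZ states are the only ones on its boundary. The remaining part of the prediction is that all non-extremal slopes outside the closed lens are liquid. Finite-size computations of Noh--Kim \cite{NK} suggest more precisely a GFF with slope-dependent amplitude.

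The known GFF limits for the six-vertex model concern $\Delta<1$. Giuliani--Mastropietro--Toninelli \cite{GMT} treat tilted states for $\Delta$ near $0$. At zero slope, Duminil-Copin--Kozlowski--Lammers--Manolescu \cite{DKLM} treat $\Delta\in[-1,-\frac12]$, the preprint \cite{O} treats the isotropic model for $\Delta\in[-1,1)$, and \cite{ADHLM} treats bounded domains. The arguments of \cite{DKLM,ADHLM} use positive association and reflection positivity, neither of which is available for ferroelectric liquid states.

Here we prove a GFF limit for all ferroelectric weights and all slopes predicted to be liquid (Theorem \ref{main}). The proof has three parts.

First we study a different model, the Hall--Littlewood (or $q$-boson) lattice. Its transfer matrices are normal, and their spectrum is completely known \cite{BIK,vD,Ko}. A sum rule in the style of Feynman \cite{F} bounds the variance of each Fourier mode of the height from above. Slavnov's formula \cite{S}, analyzed as in work on the orthogonality catastrophe \cite{An,KKMST}, gives the sum of these variances. The two answers differ by a bounded amount, so the upper bound is saturated at large scales. This forces a GFF limit, with the amplitude suggested by Haldane's theory \cite{H}.

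Second, we repeatedly exchange rows of this lattice. The exchanges leave a record along one column, and the record is a six-vertex ensemble. This is an infinite-volume version of the correspondence of Borodin--Bufetov--Wheeler \cite{BBW} and of the Yang--Baxter fields of Bufetov--Petrov \cite{BP}; see also \cite{NP}. Track exchanges were used to compare scaling limits in \cite{GM,DKKMO}.

Third, we show that the exchanges move the macroscopic field rigidly, which transfers the GFF limit to the six-vertex model. This is a Boltzmann--Gibbs principle in the sense of Brox--Rost \cite{BR}. Its usual proofs need mixing estimates that are not available here. We instead deform the row parameters into the complex plane, in a direction along which the transfer matrix remains a contraction. We deduce that the boundary of a large box carries very little information about the relevant current.

\subsection{The Model}

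Fix $0<b_1<b_2<1$. A \emph{six-vertex ensemble} declares each edge of $\Z^2$ occupied or empty, so that each vertex has as many occupied edges among its bottom and left ones as among its top and right ones. A vertex with zero or four occupied edges has weight $1$. The other weights, listed by occupied edges, are
\[
\text{bottom, top: } b_1;\qquad \text{bottom, right: } 1-b_1;\qquad \text{left, right: } b_2;\qquad \text{left, top: } 1-b_2 .
\]
A \emph{Gibbs measure} is a law on ensembles whose conditional law in each finite region, given the outside, is proportional to the product of the weights. Up to a symmetry, every six-vertex model with $\Delta>1$ has the same Gibbs measures as one of this form \cite{A2}.

The \emph{slope} $(s_1,s_2)$ of a translation-invariant measure consists of the probabilities that a vertical and a horizontal edge are occupied. We index faces by $\Z^2$. The \emph{height function} $\mathsf H$ vanishes at the face $0$ and increases by one across each occupied edge crossed leftwards or upwards. Set
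\[
q=\frac{b_1}{b_2};\qquad \kappa=\frac{1-b_1}{1-b_2};\qquad \varphi(s)=\frac{\kappa s}{1+(\kappa-1)s};\qquad
\mathfrak L=\big\{(s_1,s_2)\in(0,1)^2: s_2>\varphi(s_1)\big\}.
\]
The KPZ states have slopes $(s,\varphi(s))$. The predicted liquid region is the union of $\mathfrak L$ and its reflection in the diagonal. That reflection preserves the Gibbs property, so it suffices to consider $\mathfrak L$.

\subsection{Coordinates on the Liquid Region}

Let $P(\lambda)=\frac{1}{2\pi}(1-q^2)|1-qe^{\ii\lambda}|^{-2}$ be the Poisson kernel on $\R/2\pi\Z$. Given $B\in(0,\pi)$, let $I=[-B,B]$, and let $I^c$ be its complement in the circle. Define $Z$ and $\zeta$ by
\[
Z(\lambda)=1+\int_IP(\lambda-\mu)Z(\mu)\,d\mu;\qquad \zeta=Z(B).
\]
For $x>0$, set
\begin{equation}\label{sdef}
\mathsf s(x)=\frac1{2\pi}\int_{I^c}\frac{xe^{\ii\omega}}{xe^{\ii\omega}-1}Z(\omega)\,d\omega;\qquad
\ee(x)=\frac{\pi}{\zeta^2}\big(x\partial_x-\ii\partial_B\big)\mathsf s(x).
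\end{equation}

\begin{prop}\label{slopes}
The map $(B,x)\mapsto(\mathsf s(x),\mathsf s(\kappa x))$ is a bijection from $(0,\pi)\times(0,\infty)$ to $\mathfrak L$. The complex numbers $\ee_1=\ee(x)$ and $\ee_2=\ee(\kappa x)$ are always linearly independent over $\R$.
\end{prop}

\subsection{Results}

\begin{thm}\label{main}
Fix $(s_1,s_2)\in\mathfrak L$, let $(B,x)$ be as in Proposition \ref{slopes}, and set $\Pi(z)=z_2\ee_2-z_1\ee_1$ for $z\in\R^2$. There is a translation-invariant Gibbs measure of slope $(s_1,s_2)$ with the following properties.
\begin{enumerate}
\item For each $f\in C_c^\infty(\R^2)$ with $\int f=0$, the random variable
\[
\delta^2\sum_{z\in\Z^2}f(\delta z)\big(\mathsf H(z)-\E\,\mathsf H(z)\big)
\]
converges in law, as $\delta\to0$, to a centered Gaussian of variance
\[
-\frac{\zeta^2}{2\pi^2}\iint f(z)f(z')\log|\Pi(z-z')|\,dz\,dz'.
\]
\item For nonzero $z\in\Z^2$ with $z_1z_2\le0$, we have $\Var\mathsf H(z)=\pi^{-2}\zeta^2\log|z|+O(1)$.
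\end{enumerate}
\end{thm}

\begin{rem}
By linearity, the convergence is joint over finitely many test functions. Dimer models correspond to $\zeta=1$. Here $\zeta>1$; it tends to $1$ at the frozen boundary ($B\to0$) and to $\infty$ at the KPZ curve ($B\to\pi$). The theorem concerns the measure constructed in Section \ref{Coupling}. We do not prove that this measure is ergodic, or that it is the only one of its slope.
\end{rem}

Section \ref{Dressed} treats the integral equations and proves Proposition \ref{slopes}. Sections \ref{Lattice} and \ref{Field} analyze the Hall--Littlewood lattice, and Section \ref{Coupling} couples it to the six-vertex model. Section \ref{Proof} proves Theorem \ref{main} assuming a conditional variance estimate, which is established in Section \ref{Box}. Constants $c,C>0$ may depend on $b_1,b_2,B,x$ and on fixed test functions.

\section{Integral Equations}\label{Dressed}

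\subsection{Dressed Functions}

We also write $P$ for convolution with $P$, and we set $P_Ig=P(g\mathbf 1_I)$. For a function $g$ on the circle, let $g^\dr$ solve $g^\dr=g+P_Ig^\dr$; it is given by a convergent Neumann series. Thus $Z=1^\dr$. Put
\[
u_g=\frac{(g')^\dr}{Z};\qquad \rho=\frac1{2\pi}\int_IZ .
\]
For smooth $g$ we have
\begin{equation}\label{ids}
\begin{gathered}
\int_IZg'=\zeta\big(g^\dr(B)-g^\dr(-B)\big);\qquad
\partial_B\int_IZg=\zeta\big(g^\dr(B)+g^\dr(-B)\big);\\
\int_{I^c}Zg=\int g+\int_IZ\,(P-1)g .
\end{gathered}
\end{equation}
For the first, integrate the identity
\begin{equation}\label{deriv}
(1-P_I)(g^\dr)'=g'-g^\dr(B)P(\cdot-B)+g^\dr(-B)P(\cdot+B)
\end{equation}
against $Z$ over $I$. The second follows from $(1-P_I)\partial_BZ=\zeta\big(P(\cdot-B)+P(\cdot+B)\big)$, and the third from the definition of $Z$. In particular, $Z/2\pi$ is a probability density on $I^c$, and $\partial_B\rho=\zeta^2/\pi$. The Neumann series shows that $\rho$ increases from $0$ to $\infty$ with $B$.

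Since $P(\lambda-\mu)\ge P(\lambda+\mu)$ for $\lambda,\mu\in(0,\pi)$, the Neumann series also gives
\begin{equation}\label{odd}
g^\dr\ge g\text{ on }(0,\pi),\qquad\text{if $g$ is odd and nonnegative on }(0,\pi).
\end{equation}
This applies to the derivative of
\begin{equation}\label{bare}
(P-1)\big(-\log|1-xe^{\ii\lambda}|\big)=\log\bigg|\frac{1-xe^{\ii\lambda}}{1-qxe^{\ii\lambda}}\bigg|,\qquad x<1.
\end{equation}
That derivative is positive on $(0,\pi)$, locally uniformly as $x\to1$. The left side of \eqref{bare} is invariant under $x\mapsto1/x$.

Let $\gamma_x(\omega)$ be the branch of $\log(1-xe^{\ii\omega})$ on $(0,2\pi)$ that is real at $\pi$. Modify it on $(-B/4,B/4)$ so that it is smooth on the circle and $\gamma_x(-\omega)=\overline{\gamma_x(\omega)}$. Set $g_x=(P-1)\gamma_x$. Changing $\gamma_x$ by a function $\chi$ supported inside $I$ changes $(g_x')^\dr$ by $-\chi'$, so the values $u_{g_x}(\pm B)$ do not depend on the modification.

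\begin{lem}\label{elem}
We have $\ee(x)=-u_{g_x}(B)=\overline{u_{g_x}(-B)}$ and $\re\ee(x)>0$. As a function of $\rho$ and $y=\log x$, the function $\mathsf s$ solves $\partial_\rho^2\mathsf s+\pi^2\zeta^{-4}\partial_y^2\mathsf s=0$.
\end{lem}

\begin{proof}
Write $u=u_{g_x}$, so that $u(-B)=-\overline{u(B)}$. Let $\mathfrak f=\frac1{2\pi}\int_{I^c}Z\gamma_x$. Then $\mathsf s=\partial_y\mathfrak f$, and $\partial_y\gamma_x=-\ii\gamma_x'$ on $I^c$. By \eqref{ids},
\[
\mathsf s=\frac{-\ii}{2\pi}\int_IZg_x';\qquad
\partial_y\mathsf s=\frac{-1}{2\pi}\int_IZg_x''=-\frac{\zeta^2}\pi\re u(B);\qquad
\partial_B\mathsf s=\frac{\zeta^2}{\pi}\im u(B).
\]
This identifies $\ee$. Its real part is positive by \eqref{odd} and \eqref{bare}, the case $x=1$ following by a limit.

Next let $g=\re g_x$, $\mu=g^\dr(B)/\zeta$, and $\varepsilon=g^\dr-\mu Z$. By \eqref{ids}, $\partial_\rho\mathfrak f=\mu$. Since $\varepsilon(\pm B)=0$, we have $\varepsilon'=(g')^\dr$ and $\partial_B\varepsilon=-Z\partial_B\mu$. Differentiating $\varepsilon(B)=0$ in $B$ gives $\partial_B\mu=\re u(B)$. Hence $\partial_\rho^2\mathfrak f=-\pi^2\zeta^{-4}\partial_y^2\mathfrak f$, and it remains to differentiate in $y$.
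\end{proof}

Call a function $g$ on the circle \emph{admissible} if there are a continuous, piecewise smooth $F$ and constants $\mu\in\R$, $c>0$ such that
\begin{equation}\label{adm}
g-F\ge c\dist(\cdot,I^c);\qquad (P-1)F-\mu\ge c\dist(\cdot,I),
\end{equation}
where the left sides vanish on $I^c$ and on $I$, respectively. Integrating the second bound shows that $\mu<0$.

\begin{lem}\label{admissible}
The function $\cos\omega$ is admissible. So is $-\log|(1-x_1e^{\ii\omega})(1-x_2e^{\ii\omega})|$, with uniform constants, for all complex $(x_1,x_2)$ close enough to $(x,\kappa x)$ such that $\mathsf s(x_1)+\mathsf s(x_2)$ is real.
\end{lem}

\begin{proof}
Let $\tilde g$ be smooth and equal to $g$ outside $(-B/4,B/4)$. Set $\varepsilon=((P-1)\tilde g)^\dr-\mu Z$ and $F=\tilde g+\varepsilon\mathbf 1_I$. Then $F=g$ on $I^c$ and $(P-1)F-\mu=\varepsilon\mathbf 1_{I^c}$, so $F$ does not depend on the choice of $\tilde g$. By \eqref{ids}, $\zeta(\varepsilon(B)-\varepsilon(-B))=\int_{I^c}Zg'$. This vanishes for even $g$, and for our second function it equals $2\pi\im(\mathsf s(x_1)+\mathsf s(x_2))=0$. So we can choose $\mu$ with $\varepsilon(\pm B)=0$, which makes $F$ continuous.

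If $g=\cos$, or $g=-\log|1-xe^{\ii\omega}|$ with positive $x\ne1$, take $\tilde g=g$. Then $\varepsilon$ is even, and $\varepsilon'\ge((P-1)g)'>0$ on $(0,\pi)$ by \eqref{deriv} and \eqref{odd}. This gives \eqref{adm}, uniformly as $x\to1$ and thus also at $x=1$. Adding two such functions covers $(x_1,x_2)=(x,\kappa x)$. Under a small perturbation, \eqref{adm} persists near $\pm B$ because $\varepsilon$ changes little in $C^1$. It persists elsewhere because $F$, $\mu$, and $e^{-g}$ change little uniformly.
\end{proof}

\subsection{Proof of Proposition \ref{slopes}}

We begin with independence, using the argument behind the Rad\'o--Kneser--Choquet theorem (see \cite{AN}). If $c_1\ee_1+c_2\ee_2=0$ at some point, with real $(c_1,c_2)\neq(0,0)$, then $V=c_1\mathsf s(x)+c_2\mathsf s(\kappa x)$ has a critical point there. Subtract a constant so that the critical value is $0$. The function $V$ is a bounded, real analytic solution of the equation of Lemma \ref{elem} in the half-plane $\rho>0$. As $B\to0$ we have $\mathsf s(x)\to\mathbf 1_{x>1}$, locally uniformly in $x\ne1$. So $V$ is nonconstant, and its boundary values are constant on each of three intervals.

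The diffusion associated with this equation almost surely hits $\rho=0$, at a point with nonatomic law. By optional stopping, each component of $\{V>0\}$ or $\{V<0\}$ therefore abuts a boundary interval of the same sign. One of the two signs occurs on at most one interval, so the region of that sign is connected. On the other hand, at least four sectors of alternating sign meet at the critical point. Joining two sectors of the connected region gives a closed curve that separates a sector of the other sign from the boundary. This is a contradiction.

By Lemma \ref{elem}, $\mathsf s$ increases strictly from $0$ to $1$ in $x$. Fix $s_1$, and define $x=x(B)$ by $\mathsf s(x)=s_1$. By independence, $\mathsf s(\kappa x(B))$ has nonzero derivative in $B$. As $B\to0$ we have $x\to1$, so $\mathsf s(\kappa x)\to1$. As $B\to\pi$, the density $Z/2\pi$ on $I^c$ concentrates at $\pi$. Thus $\mathsf s(x)\to x/(1+x)$ and $\mathsf s(\kappa x)\to\varphi(s_1)$. This proves bijectivity. \qed

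\section{The Hall--Littlewood Lattice}\label{Lattice}

From now on $(B,x)$ is fixed. This section defines the auxiliary model on a ring and estimates its spectrum.

\subsection{Transfer Matrices}

On $\ell^2(\Z_{\ge0})$, let $\nu|m\rangle=m|m\rangle$ and $\bb|m\rangle=\sqrt{1-q^m}\,|m-1\rangle$. Take one copy for each site $k\in\Z/N\Z$, and set
\[
T(x)=\operatorname{tr}\big(\mathsf L_1(x)\cdots\mathsf L_N(x)\big);\qquad
\mathsf L_k(x)=\begin{pmatrix}1&x\bb_k\\ \bb_k^*&x\end{pmatrix}.
\]
Let bond $k$ join sites $k$ and $k+1$. The matrix index $\iota(k)\in\{0,1\}$ between $\mathsf L_k$ and $\mathsf L_{k+1}$ counts the particles that cross bond $k$ to the right. The $T(x)$ commute, preserve the particle number, and satisfy $T(x)^*=\bar x^NT(1/\bar x)$; so they are normal. Let $\tau$ shift all particles right by one site, and let $\mathsf A=T'(0)=\sum_ka_k$, where $a_k=\bb_{k+1}^*\bb_k$.

Given $\lambda\in\R^n$, define
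\[
\xi(\omega)=\frac{N\omega}{2\pi}+\sum_{j=1}^n\int_0^{\omega-\lambda_j}P;\qquad
\Lambda(x;\lambda)=\prod_{j=1}^n\frac{1-qxe^{\ii\lambda_j}}{1-xe^{\ii\lambda_j}}+x^N\prod_{j=1}^n\frac{q-xe^{\ii\lambda_j}}{1-xe^{\ii\lambda_j}}.
\]
Let $\Psi(\lambda)$ be the algebraic Bethe vector. Its coordinate at $(\nu_1,\ldots,\nu_N)$ is a multiple of a Hall--Littlewood polynomial in the $e^{-\ii\lambda_j}$, homogeneous of degree $\sum_kk\nu_k$. We use the following two known facts.

\begin{prop}[{\cite{BIK,vD,Ko,S}}]\label{bethe}
\leavevmode
\begin{enumerate}
\item The vectors $\Psi(\lambda)$, over all sets of $n$ distinct points $\lambda_j$ of the circle with $\xi(\lambda_j)\in\Z+\frac{n+1}2$ for each $j$, form a basis of the $n$-particle space. They are eigenvectors of $T(x)$ and $\tau$, with eigenvalues $\Lambda(x;\lambda)$ and $e^{\ii\sum\lambda_j}$.
\item For such $\lambda$ and arbitrary $\mu\in\mathbb C^n$, and for constants $c_1,c_2$ not depending on $\mu$,
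\[
\langle\Psi(\lambda),\Psi(\mu)\rangle=c_1e^{c_2\sum\mu_k}\,
\frac{\prod_{j,k}\big(1-e^{\ii(\lambda_j-\mu_k)}\big)}{\prod_{j<k}\sin\frac{\mu_k-\mu_j}2}\,
\det\big[\partial_{\lambda_j}\Lambda(e^{-\ii\mu_k};\lambda)\big].
\]
\end{enumerate}
\end{prop}

The second is Slavnov's formula. It applies because the monodromy matrix, multiplied by $q^{-\sum\nu_k/2}$, is intertwined by the symmetric six-vertex $R$-matrix.

We call these basis vectors \emph{states}. The $N+n$ points of the circle where $\xi\in\Z+\frac{n+1}2$ are the \emph{vacancies}. They consist of the \emph{roots} $\lambda_j$ and of $N$ \emph{holes} $\omega_h$. The numerator of $\Lambda(e^{-\ii\omega};\lambda)$ vanishes exactly at the vacancies. So
\begin{equation}\label{holes}
\Lambda(x;\lambda)=\prod_{h=1}^N(1-xe^{\ii\omega_h});\qquad \mathsf A=(1-q)\sum_je^{\ii\lambda_j}=-\sum_he^{\ii\omega_h},
\end{equation}
where, as below, we use one symbol for an operator and its eigenvalue.

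For $F$ continuous and piecewise smooth, with mean $\bar F$, every state satisfies
\begin{equation}\label{em}
\sum_hF(\omega_h)=N\bar F+\sum_j(P-1)F(\lambda_j)+O(N^{-1}),
\end{equation}
uniformly in $n$. Indeed, by the trapezoid rule in the variable $\xi$, the sum of $F$ over all vacancies differs from $\int F\xi'$ by at most the total variation of $F'/\xi'$. That is $O(1/N)$, since $\xi'\ge N/2\pi$ and $|\xi''|\le C\xi'$.

The map $\lambda\mapsto(\xi(\lambda_j))_j$ has Jacobian $G$ given by
\[
(Gy)_j=\frac N{2\pi}y_j+\sum_lP(\lambda_j-\lambda_l)(y_j-y_l).
\]
So it is the gradient of a strongly convex function, hence a bijection of $\R^n$, and $\|G^{-1}\|\le2\pi/N$ on $\ell^1$, $\ell^2$, and $\ell^\infty$. Let $n_0=\lfloor\rho N\rfloor$. The \emph{reference state} $\lambda^0$ has $n=n_0$ and $\xi(\lambda_j^0)=j-\frac{n+1}2$. The solutions $\lambda_j$ of $\frac N{2\pi}\int_0^{\lambda_j}Z=j-\frac{n+1}2$ satisfy these equations up to $O(1)$, so they are within $O(1/N)$ of the $\lambda^0_j$. In particular, in the reference state,
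\begin{equation}\label{cond}
\sum_jg(\lambda_j^0)=\frac N{2\pi}\int_IZg+O(1)\quad\text{for smooth }g;\qquad \xi'=\frac{NZ}{2\pi}+O(1).
\end{equation}

\subsection{Bounds for All States}

Following the dressed energy formalism of \cite{YY}, we measure the distance of a state from the reference state by
\[
\mathcal E=\sum_j\dist(\lambda_j,I)+\sum_h\dist(\omega_h,I^c).
\]
Call a vacancy \emph{misplaced} if its term here is positive. Vacancies are spaced by at least $c/(N+n)$, so at most $C\sqrt{(N+n)\mathcal E}+C$ are misplaced. If $g$ is admissible, then \eqref{adm} and \eqref{em} give, for all $N$, $n$ and all states,
\begin{equation}\label{lp}
\sum_hg(\omega_h)\ge N\bar F+\mu n+c\mathcal E-CN^{-1}.
\end{equation}
For the reference state $\mathcal E=O(1/N)$, and the two sides differ by $O(1/N)$. For $g=\cos$ the left side is always at most $N\bar F+\mu n+C\mathcal E+C/N$.

\begin{lem}\label{count}
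For fixed $c_0>0$ and $w\ge c_0N^{2/3}$, the sum of $e^{-c_0w\mathcal E}$ over all states, with any number of particles, is at most $C^w$.
\end{lem}

\begin{proof}
Since $\mu<0$, the upper bound for $g=\cos$ gives $n\le C(N+\mathcal E)$. For $R\ge N$, the number of states with $\mathcal E\le R$ is thus at most $e^{CR}$, by a dimension count. For $1\le R\le N$, list the vacancies in $(-\pi,\pi]$ in order. A state is determined by $n$, the value of $\xi$ at the first vacancy, the interval of indices of vacancies in $I$, and the misplaced indices. So there are at most $\exp(C\sqrt{NR}\log N)$ states. Summing over integers $R\ge1$ proves the lemma.
\end{proof}

\subsection{Low-Lying States}

Now restrict to $n=n_0$. Let $\Omega$ be the normalized reference vector, with eigenvalues $\Lambda_0(x)$ and $\mathsf A_0=N\bar a$. Define commuting operators
\[
\T_x=\frac{T(x)}{\Lambda_0(x)};\qquad E=\mathsf A_0-\re\mathsf A;\qquad D=|\mathsf A-\mathsf A_0|;\qquad \tau=e^{\ii K},\quad K\in(-\pi,\pi].
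\]
Let $v=u_g(B)$ for $g=-(1-q)\cos$. It is positive by \eqref{odd}. By \eqref{cond} and \eqref{ids},
\begin{equation}\label{abar}
\bar a=\frac1{2\pi}\int_IZg''+O(N^{-1})=\frac{v\zeta^2}\pi+O(N^{-1}).
\end{equation}

\begin{prop}\label{low}
There is $\epsilon_0>0$ such that the following holds for large $N$. For each state with $D\le\epsilon_0$ there are $p_\pm\ge0$ such that, with $p=p_++p_-$,
\[
K=p_+-p_-;\qquad E=vp+O(p^2);\qquad cp\le E\le D\le Cp;
\]
\[
\log\T_x=-\ee(x)p_+-\overline{\ee(x)}p_-+O(p^2+N^{-1}),
\]
and likewise with $\kappa x$ in place of $x$. Moreover, $\Omega$ can be taken positive, $E\ge0$, and $\|\T_x\|\le1$ for all $x>0$.
\end{prop}

\begin{proof}
By \eqref{lp} with $g=\cos$, we have $\mathcal E\le C(E+1/N)$. So for small $\epsilon_0$ there is no hole in $[-B/2,B/2]$. Order the roots in $(-\pi,\pi]$. Then $\xi(\lambda_j)=j-\frac{n+1}2+l+d_j$, where $l\in\Z$ and $d_j$ is the signed number of holes between $0$ and $\lambda_j$. Let $p_\pm=\frac{2\pi}N\sum_j\max\{\pm d_j,0\}$.

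The number $Np_+/2\pi$ counts pairs of a hole $\omega$ and a root $\lambda$ with $0<\omega<\lambda$. At most $CN\mathcal E$ pairs have $\lambda\le B$ or $\omega\ge B$, and in the other pairs both members are misplaced. Arguing likewise for $p_-$, we get $p\le C(\mathcal E+1/N)\le C\epsilon_0$.

For $t\in[0,1]$, let $\lambda(t)$ solve $\xi(\lambda_j)=j-\frac{n+1}2+td_j$. Then $\dot\lambda=G^{-1}d$, so $\|\lambda(t)-\lambda^0\|_1\le p$. Also $\lambda_j=\lambda_j(1)+2\pi l/N$, and hence $\mathsf A=e^{2\pi\ii l/N}(\mathsf A_0+O(p))$. As $\mathsf A_0\ge cN$ and $D\le\epsilon_0$, we get $l\in N\Z$. So our state is $\lambda(1)$.

For smooth $g$, the definition of $u_g$ and \eqref{cond} show that $G$ maps $(u_g(\lambda_j(t)))_j$ to $(\frac N{2\pi}g'(\lambda_j(t))+O(1))_j$. Since $G$ is symmetric,
\[
\partial_t\sum_jg(\lambda_j(t))=\frac{2\pi}N\sum_jd_j\big(u_g(\lambda_j(t))+O(N^{-1})\big).
\]
The $d_j$ are nondecreasing, so $\pm d_j>0$ implies $\lambda_j(t)=\pm B+O(p)$; note that $p\ge2\pi/N$ unless $p=0$. Thus
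\[
\sum_jg(\lambda_j)-\sum_jg(\lambda_j^0)=u_g(B)p_+-u_g(-B)p_-+O(p^2).
\]
Taking $g=\cos$ and $g=\sin$ gives the claims on $E$ and $D$. Taking $g=g_x$ and using \eqref{holes}, \eqref{em}, and Lemma \ref{elem} gives the claim on $\T_x$. Summing the equations for $\lambda(1)$ gives $K=p_+-p_-$.

Finally, the Perron--Frobenius vector of $\re\mathsf A$ is a state with $\mathsf A$ real and $E\le0$. By \eqref{lp} it has $D=|E|=O(1/N)$, so the above forces $p=0$. Hence it is $\Omega$. A normal nonnegative matrix with a positive eigenvector has norm equal to the corresponding eigenvalue, so $\|\T_x\|\le 1$.
\end{proof}

We call states with $D\le\epsilon_0$ \emph{good} and the others \emph{bad}. For each $\epsilon>0$, the proposition gives
\begin{equation}\label{dsq}
D^2\le\epsilon E+C_\epsilon D^4\qquad\text{for all states with $n_0$ particles.}
\end{equation}

Given \emph{rapidities} $x_t\in\{x,\kappa x\}$ for $t\in\Z$, the \emph{Hall--Littlewood process} on the ring is defined as follows. The probability of a history of occupation numbers and crossings $\iota_t(k)$ between times $t_1$ and $t_2$ is the corresponding term in the expansion of $\langle\Omega,\T_{x_{t_2-1}}\cdots\T_{x_{t_1}}\Omega\rangle=1$. Its height function is defined, up to a constant, by
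\[
h_{t+1}(k)-h_t(k)=\iota_t(k);\qquad h_t(k-1)-h_t(k)=\nu_k\text{ at time }t.
\]
We call $h_t$ a \emph{row}. The totals $\mathcal N_t=\sum_k\iota_t(k)$ are independent, with generating functions $\Lambda_0(x_te^\theta)/\Lambda_0(x_t)$. By \eqref{holes}, \eqref{cond}, and \eqref{sdef},
\begin{equation}\label{flux}
N^{-1}\E\mathcal N_t\to\mathsf s(x_t);\qquad N^{-1}\Var\mathcal N_t\to\pi^{-1}\zeta^2\re\ee(x_t).
\end{equation}

\section{Fluctuations of the Hall--Littlewood Process}\label{Field}

\subsection{Sum Rules}

Let $\tilde h(k)$ be $h(k)+kn_0/N$ minus its average over the ring. It is a function of the occupation numbers, and $\tilde h(0)=\text{const}-N^{-1}\sum_{k=1}^Nk\nu_k$. Let $X=\tilde h(0)\Omega$, and let $\mm$ be the measure giving each state the squared norm of the component of $X$ along it. It gives no mass to $K=0$.

For a sequence $\psi$ on $\Z$, write $h[\psi]=\sum_k\psi(k)h(k)$ and $\hat\psi(K)=\sum_k\psi(k)e^{\ii Kk}$. Then $\tilde h[\psi]\Omega=\hat\psi(K)X$. By \eqref{flux}, the ring average of $h_{t+1}-h_t$ has variance $O(1/N)$. So centered linear statistics of height differences can be computed from $\tilde h$, up to errors that vanish as $N\to\infty$.

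\begin{lem}\label{sum}
The mass of $E\,d\mm$ at each nonzero value of $K$ is $\bar a/2N$, and that of $E^3\,d\mm$ is at most $CK^2/N$. Moreover, $\int D^4K^{-2}\,d\mm\le C$.
\end{lem}

\begin{proof}
The operator $a_k$ raises $h(k)$ by one. So
\begin{equation}\label{ax}
(\mathsf A-\mathsf A_0)X=(a_0-\bar a)\Omega;\qquad (\mathsf A^*-\mathsf A_0)X=-(a_0^*-\bar a)\Omega.
\end{equation}
For an operator $Y$ we have $\langle Y\Omega,EY\Omega\rangle+\langle Y^*\Omega,EY^*\Omega\rangle=\langle\Omega,[Y^*,[E,Y]]\Omega\rangle$. If $Y$ is a Fourier mode of $\tilde h$ or of $a-a^*$, the two terms on the left are equal by complex conjugation. For $Y=\sum_ke^{\ii Kk}\tilde h(k)$ the right side is $N\bar a$, which is the first claim. For $Y=\sum_ke^{\ii Kk}(a_k-a_k^*)$ it is $N$ times an even trigonometric polynomial in $K$, with bounded degree and coefficients, that vanishes at $K=0$. With \eqref{ax} this gives the second claim. The third follows from $(\mathsf A-\mathsf A_0)^2X=[\mathsf A,a_0]\Omega=(1-\tau^{-1})[a_1,a_0]\Omega$.
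\end{proof}

\begin{lem}\label{mass}
We have $\|X\|^2=\frac{\zeta^2}{2\pi^2}\log N+O(1)$.
\end{lem}

\begin{proof}
Write $\lambda=\lambda^0$ and $\mu_k=\lambda_k+\phi/N$, for $\phi$ in a small fixed complex disk. By homogeneity, $\chi(\phi)=\langle\Psi(\lambda),\Psi(\mu)\rangle$ is proportional to the characteristic function of $\tilde h(0)$ plus a constant. By Cauchy's estimate, it suffices to show that
\begin{equation}\label{chi}
\log\chi(\phi)=-\frac{\zeta^2\phi^2}{4\pi^2}\log N+(\text{an affine function of }\phi)+O(1).
\end{equation}
Let $F_k=\xi(\mu_k)-\xi(\lambda_k)=\frac{\phi}{2\pi}Z(\lambda_k)+O(1/N)$, where $\xi$ is that of the reference state. Proposition \ref{bethe} gives $\chi=c_1'e^{c_2'\phi}\prod_{j,k}(1-qe^{\ii(\lambda_j-\mu_k)})\det[m_{jk}]$, with
\[
m_{jk}=\big(1-e^{-2\pi\ii F_k}\big)\,\partial_{\lambda_j}\log\frac{1-qe^{\ii(\lambda_j-\mu_k)}}{1-e^{\ii(\lambda_j-\mu_k)}}-2\pi\ii e^{-2\pi\ii F_k}P(\mu_k-\lambda_j).
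\]
The logarithmic derivative here differs from $\xi'(\mu_k)/(\xi(\mu_k)-\xi(\lambda_j))$ by a function of $(\lambda_j,\mu_k)$ that is bounded and holomorphic in a fixed neighborhood of $I^2$. Hence
\[
\frac{m_{jk}}{2\pi\ii\,\xi'(\mu_k)}=\mathsf S_{jk}+\mathsf K_{jk};\qquad
\mathsf S_{jk}=\frac{1-e^{-2\pi\ii F_k}}{2\pi\ii(k+F_k-j)}=\int_0^1e^{-2\pi\ii(k+F_k-j)y}\,dy,
\]
where $N\mathsf K_{jk}$ is a bounded holomorphic function of $\lambda_j$. Cauchy's formula writes $\mathsf K$ as an integral of rank one matrices of bounded norm, so its trace norm is bounded. Expanding $e^{-2\pi\ii F_ky}$ in a power series gives $\|\mathsf S-1\|\le C|\phi|$. Also $\mathsf S+\mathsf K$ is within $C|\phi|$ of its value $G\operatorname{diag}(1/\xi'(\lambda_k))$ at $\phi=0$, so it has a bounded inverse. Therefore $|\det(\mathsf S+\mathsf K)/\det\mathsf S|$ is bounded above and below. The quantities $\sum_{j,k}\log(1-qe^{\ii(\lambda_j-\mu_k)})$, $\sum_k\log\xi'(\mu_k)$, and $\sum_kF_k$ have bounded second derivatives in $\phi$. It remains to treat $\mathsf S$.

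By the Cauchy determinant and the product formula for the sine,
\[
\log\det\mathsf S+\pi\ii\sum_kF_k=\sum_k\sum_{d\ge1}\log\Big(1-\frac{F_k^2}{d^2}\Big)-\sum_{j<k}\log\Big(1-\frac{F_jF_k}{(k-j)(k-j+F_k-F_j)}\Big).
\]
With $d=k-j$ we have $|F_k-F_j|\le Cd/N$. So the last summand is the average of $\log(1-F_j^2/d^2)$ and $\log(1-F_k^2/d^2)$, up to $O(N^{-2}+N^{-1}d^{-2})$. The right side thus equals
\[
-\frac12\sum_kF_k^2\Big(\frac1k+\frac1{n+1-k}\Big)+O(1)=-\frac{F_1^2+F_n^2}2\log N+O(1).
\]
This proves \eqref{chi}.
\end{proof}

\begin{cor}\label{single}
We have $\int\big|\frac E{v|K|}-1\big|\,d\mm\le C$.
\end{cor}

\begin{proof}
By Lemma \ref{sum} and \eqref{abar}, $\int\frac E{v|K|}d\mm=\frac{\zeta^2}{2\pi^2}\log N+O(1)$. By Lemma \ref{mass}, the integral without absolute values is therefore bounded. The negative part of the integrand is at most $CE$ on good states, by Proposition \ref{low}, and at most $1\le CD^4K^{-2}$ on bad ones. Both bounds have bounded integral.
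\end{proof}

\subsection{Infinite Volume}

On good states $1\le CE/|K|$, and on bad ones $1\le CD^4$. So Lemma \ref{sum} shows that $\E\nu_k^2$ is bounded. Fix a subsequence of $N$ along which the law of the gradient of $h$ converges locally, for every sequence of rapidities. We also require weak convergence of the $K$-marginals of the bounded measures $D^4K^{-2}d\mm$ and $|\frac E{v|K|}-1|\,d\mm$. We call the limit the \emph{Hall--Littlewood process on the line}. It is stationary in $k$ and is Gibbs for the weights given by the $\mathsf L_k$.

From now on, $N\to\infty$ along this subsequence before any other limit, and we drop errors that vanish with $N$. Writing $\nabla$ for the discrete derivative, Lemma \ref{sum} gives
\begin{equation}\label{basic}
\int|\hat\psi|^2E\,d\mm=\frac{v\zeta^2}{2\pi}\|\psi\|_2^2;\qquad \int|\hat\psi|^2D^4\,d\mm\le C\|\nabla\psi\|_1^2 .
\end{equation}
If $\psi(k)=f(\delta k)$ with $f$ in a bounded set of Schwartz functions, then the second integral tends to $0$ with $\delta$. This follows by dominated convergence, since $|K\hat\psi(K)|\le C(|K|/\delta)(1+|K|/\delta)^{-2}$.

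\begin{lem}\label{var}
For any rapidities and any $m\ge1$, the following hold.
\begin{enumerate}
\item If $\sum_k\psi(k)=0$, then $\Var h_t[\psi]\le C\int_{-\pi}^\pi|\hat\psi|^2|K|^{-1}dK+C\|\nabla\psi\|_1^2$.
\item $\Var(h_{t+m}[\psi]-h_t[\psi])\le Cm\|\psi\|_2^2+C\|\nabla\psi\|_1^2$.
\item $\Var(h_{t+m}(0)-h_t(0))=\pi^{-2}\zeta^2\log m+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first variance is $\int|\hat\psi|^2d\mm$. The second is $2\int|\hat\psi|^2(1-\re\mathcal U)\,d\mm$, where $\mathcal U$ is a product of $m$ operators $\T_{x_t}$. Bad states contribute at most $C\|\nabla\psi\|_1^2$ to each. On good states use $1\le CE/|K|$ and $|1-\mathcal U|\le CmE$, respectively.

For the third claim take $\hat\psi=1$. Bad states, and good ones with $|K|\le1/m$, contribute $O(1)$. On the other good states $|\mathcal U|\le e^{-cm|K|}$, which has bounded integral. Finally, $\mm(|K|>1/m)=\frac{\zeta^2}{2\pi^2}\log m+O(1)$ by Corollary \ref{single}.
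\end{proof}

\subsection{Convergence to the Free Field}

The \emph{alternating} process has $x_{2t}=x$ and $x_{2t+1}=\kappa x$. For a field $Y$ on $\Z^2$, write $Y\langle f\rangle=\delta^2\sum_zf(\delta z)Y(z)$.

\begin{prop}\label{gff}
In the alternating process, let $H(k,t)$ be $h_{2t}(k)-h_0(0)$ minus its mean. If $f\in C_c^\infty(\R^2)$ and $\int f=0$, then $H\langle f\rangle$ converges in law to a centered Gaussian, with variance given by the covariance kernel
\[
-\frac{\zeta^2}{2\pi^2}\log\big|\ii(k-k')+(t-t')(\ee_1+\ee_2)\big|.
\]
\end{prop}

\begin{proof}
Let $\mathcal S_0$ consist of the real Schwartz functions $g$ on $\R$ whose Fourier transform $\hat g(K)=\int g(u)e^{\ii Ku}du$ is compactly supported away from $0$. Set
\[
\mathcal Q(g,\tilde g)=\frac{\zeta^2}{4\pi^2}\int\overline{\hat g}\,\hat{\tilde g}\,\frac{dK}{|K|};\qquad \psi(k)=\delta g(\delta k);\qquad W(g)=e^{\ii\tilde h[\psi]};\qquad V(g)=e^{\mathcal Q(g,g)/2}W(g)\Omega .
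\]
The errors below depend on $g$ only through the support of $\hat g$ and finitely many seminorms.

\emph{Step 1.} On the support of $\hat\psi$ we have $c\delta\le|K|\le C\delta$. There, $|\frac E{v|K|}-1|$ has integral $o(1)$, by Corollary \ref{single} and our choice of subsequence. Its cube has bounded integral, by Lemma \ref{sum}. So its square has integral $o(1)$, which means that
\begin{equation}\label{mode}
\big\|(E-v|K|)\tilde h[\psi]\Omega\big\|=o(\delta).
\end{equation}

\emph{Step 2.} Since $W^*a_kW=e^{-\ii\psi(k)}a_k$ and the $a_k$ are bounded,
\[
W^*EW\Omega=\ii E\tilde h[\psi]\Omega+\frac14\sum_k\psi(k)^2(a_k+a_k^*)\Omega+O(\delta^2).
\]
By \eqref{ax}, \eqref{dsq}, and \eqref{basic}, we may replace $a_k$ and $a_k^*$ here by $\bar a$, at a cost $O(\delta^{3/2})$. Let $g_t$ have transform $e^{-t|K|}\hat g$. Then \eqref{mode} and \eqref{abar} give $\partial_tV(g_t)=-(v\delta)^{-1}EV(g_t)+o(1)$. As $E\ge0$, Duhamel's formula yields
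\begin{equation}\label{ou}
e^{-tE/v\delta}V(g)=V(g_t)+o(1).
\end{equation}
Pair this with $\Omega$ and let $t\to\infty$ after $\delta\to0$. By Lemma \ref{var}, we obtain $\langle\Omega,V(g)\rangle\to1$.

\emph{Step 3.} Similarly, $\|DW\Omega\|\le\|D\tilde h[\psi]\Omega\|+O(\delta)=o(\delta^{1/2})$. So $V(g)$ is carried, up to $o(1)$, by good states with $p=o(\delta^{1/2})$. Let $\ee=\ee_1+\ee_2$ and $m=\lfloor t/\delta\rfloor$. On those states, Proposition \ref{low} gives
\[
(\T_{\kappa x}\T_x)^m=e^{-m\re(\ee)E/v}\,\tau^{-\lfloor m\im\ee\rfloor}+o(1).
\]
With \eqref{ou}, this shows $(\T_{\kappa x}\T_x)^mV(g)=V(S_tg)+o(1)$, where $S_t$ multiplies $\hat g(K)$ by $e^{-t\ee K}$ for $K>0$ and by $e^{-t\bar\ee|K|}$ for $K<0$.

A joint characteristic function at finitely many times is the expectation in $\Omega$ of a product of such powers and of operators $W$. We evaluate it using
\[
W(\tilde g)V(g)=e^{-\mathcal Q(\tilde g,g)-\mathcal Q(\tilde g,\tilde g)/2}V(g+\tilde g).
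\]
The limit is Gaussian, with covariance $\mathcal Q(\tilde g,S_tg)$ at time separation $t$. This is the covariance given by the stated kernel.

\emph{Step 4.} Write $f(u,t)=g(u,t)+\gamma(t)M^{-1}\chi(u/M)$, where $\chi\in C_c^\infty$ has integral one and $\int g(u,t)\,du=0$. Then $\int\gamma=0$, so by the second part of Lemma \ref{var} the last term contributes variance $O(1/M)$. The first two parts of that lemma let us replace the time integral of $g$ by a Riemann sum, and each $g(\cdot,t)$ by an element of $\mathcal S_0$. The resulting $L^2$ errors can be made arbitrarily small as $\delta\to0$, and the same holds for the limiting field. So the proposition follows from Step 3.
\end{proof}

\section{Coupling With the Six-Vertex Model}\label{Coupling}

\subsection{Exchanging Two Rapidities}

Consider two consecutive time steps with rapidities $x_1,x_2$. Index their crossings of a bond by $00,10,01,11$, the earlier step first. A single site has the matrix
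\begin{equation}\label{mmat}
\mathsf M(x_1,x_2)=\begin{pmatrix}
1&x_1\bb&x_2\bb&x_1x_2\bb^2\\
\bb^*&x_1&x_2\bb\bb^*&x_1x_2\bb\\
\bb^*&x_1\bb^*\bb&x_2&x_1x_2\bb\\
(\bb^*)^2&x_1\bb^*&x_2\bb^*&x_1x_2
\end{pmatrix}.
\end{equation}
From $\bb\bb^*=1-q^{\nu+1}$ and $\bb^*\bb=1-q^\nu$, one checks the Yang--Baxter equation (see \cite{BBW})
\begin{equation}\label{ybe}
\mathsf M(x,\kappa x)\,\mathsf R=\mathsf R\,\mathsf M(\kappa x,x);\qquad
\mathsf R=(1)\oplus\begin{pmatrix}1-b_1&b_1\\b_2&1-b_2\end{pmatrix}\oplus(1).
\end{equation}
Here $\mathsf R(\eta,\eta')$ is the six-vertex weight with (bottom, left) edges $\eta$ and (right, top) edges $\eta'$.

\begin{lem}\label{idle}
Fix a time interval $[0,w]$, and call a bond $k$ \emph{idle} if $h_w(k)=h_0(k)$. On the line, there are almost surely infinitely many idle bonds in each direction.
\end{lem}

\begin{proof}
Consider the tail event that there are only finitely many in a given direction. By stationarity, on this event there are almost surely none at all. Replace $h_t(k)$ by $\min\{h_t(k),h_0(0)+(t-w)_+\}$ for all $k\ge0$. The result is a height function for which bond $0$ is idle. It almost surely differs from $h$ at finitely many points, by Lemma \ref{var} and the bounds $\rho>0$ and $\mathsf s<1$. By the Gibbs property, bond $0$ is therefore idle with positive probability on any tail event of positive probability. So our event is null.
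\end{proof}

Suppose that $(x_{t-1},x_t)=(x,\kappa x)$, and condition on all rows except $h_t$. The bonds idle during $[t-1,t+1]$ cut $h_t$ into finite, independent pieces. Let $k_-<0<k_+$ be the nearest such bonds. Let $Z_-(\eta)$ and $Z_+(\eta)$ be the partition functions of $h_t$ between $k_\mp$ and bond $0$, given the crossings $\eta$ of bond $0$. Define $Z'_\pm$ likewise for the order $(\kappa x,x)$. Iterating \eqref{ybe} gives $Z_+=\mathsf RZ_+'$ and $Z_-\mathsf R=Z_-'$.

An \emph{exchange} replaces $h_t$ in two steps.
\begin{enumerate}
\item Given the old crossings $\eta$ of bond $0$, choose new ones $\eta'$ with probability
\[
\mathsf R(\eta,\eta')Z'_+(\eta')/Z_+(\eta).
\]
\item Sample the rest of the new row from its conditional law for the order $(\kappa x,x)$, given $h_{t-1}$, $h_{t+1}$, and $\eta'$.
\end{enumerate}
The old $\eta$ has law proportional to $Z_-Z_+$, so $\eta'$ has law proportional to $Z_-'Z_+'$. The law of the other rows does not depend on the order of the two rapidities. Indeed, on the ring $T(xe^\theta)$ and $T(\kappa xe^\theta)$ commute for all $\theta$, which also accounts for the total number of crossings. So an exchange produces the Hall--Littlewood process with the two rapidities swapped.

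\subsection{The Gibbs Measure}

Let $\Sigma_0$ be an alternating process. Exchange all its odd rows independently, and relabel so that row $t$ of the result is the former position $t+1$. This gives another alternating process $\Sigma_1$. We thus obtain a stationary Markov chain $(\Sigma_j)_{j\in\Z}$.

Attach rows $2t$ and $2t+1$ of $\Sigma_j$ to the faces $(-t,t+j)$ and $(-t-1,t+j)$. This is consistent, and assigns a row $h(\cdot\,;z)$ to each face $z$. A step left has rapidity $x$, and a step up has rapidity $\kappa x$. An exchange moves an up-left path of faces across one vertex. Every finite up-left path is reached from some $\Sigma_j$ by finitely many exchanges with fresh randomness. So the rows along it form a Hall--Littlewood process. Normalize $h(0;0)=0$ and set
\[
\mathsf H(z)=h(0;z).
\]

\begin{prop}\label{gibbs}
$\mathsf H$ is the height function of a translation-invariant Gibbs measure of slope $(\mathsf s(x),\mathsf s(\kappa x))$.
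\end{prop}

\begin{proof}
The gradient of $h$ is stationary under the shifts $(-1,1)$ and $(0,1)$ of $z$, and the slope is given by \eqref{flux}. Consider a rectangle of faces. Condition on the rows at its lower right and upper left corners, and let $k_+>0$ be the first bond idle between them. Sweep an up-left path from the lower left boundary to the upper right one by exchanges.

At each stage, consider the ensemble in the swept region together with the current rows between bonds $0$ and $k_+$. We claim that their joint law is proportional to the product of the vertex weights, the Hall--Littlewood weights, and a function of the lower left boundary data. This holds initially. At an exchange, summing over the old row gives $Z_+(\eta)$, which cancels the denominator in the first step. What remains is $\mathsf R(\eta,\eta')$ times the weight of the new row. This proves the claim.

At the end, sum over the rows. The law of the ensemble in the rectangle is then the product of its vertex weights and a function of its boundary data. This is the Gibbs property.
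\end{proof}

The second part of Theorem \ref{main} now follows from the third part of Lemma \ref{var}.

\section{Proof of Theorem \ref{main}}\label{Proof}

It remains to transfer Proposition \ref{gff} from $\Sigma_0$ to $\mathsf H$.

\subsection{The Residual Current}

Define real numbers $\alpha,\beta,\sigma^2$ by
\begin{equation}\label{ab}
(1-\beta)\ee_1-\beta\ee_2=\ii\alpha;\qquad \sigma^2=\pi^{-1}\zeta^2\big((1-\beta)^2\re\ee_1+\beta^2\re\ee_2\big).
\end{equation}
In the alternating process, let $r(k,t)=r_t(k)$ be
\[
(1-\beta)\iota_{2t}(k)-\beta\iota_{2t+1}(k)-\alpha\big(h_{2t}(k+1)-h_{2t}(k)\big)
\]
minus its mean. The next lemma also holds on the ring, up to errors vanishing with $N$.

\begin{lem}\label{rlem}
The sum of $r$ over an $\ell\times w$ rectangle has variance at most $C(\ell w+w^2)$. For $f\in C_c^\infty(\R^2)$, uniformly over its translates, $\Var r\langle f\rangle\le\delta^2(\sigma^2\|f\|_2^2+o(1))$.
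\end{lem}

\begin{proof}
The conditional expectation of $r_t[\psi]$ given the past up to time $2t$ corresponds to the vector
\[
\big((1-\beta)(\T_x^*-1)-\beta\T_x^*(\T_{\kappa x}^*-1)-\alpha(\tau-1)\big)\hat\psi(K)X .
\]
By Proposition \ref{low} and \eqref{ab}, the terms linear in $p_\pm$ cancel, so the operator in parentheses is $O(D^2)$. By \eqref{basic}, this conditional expectation has norm at most $C\|\nabla\psi\|_1$. Its norm is $o(1)$ if $\psi(k)=f(\delta k,\delta t)$. After it is subtracted, the $r_t[\psi]$ are martingale differences. So the first claim follows from the second part of Lemma \ref{var} and the triangle inequality.

For the second it suffices to show $\Var r_t[\psi]=\sigma^2\|\psi\|_2^2+o(1/\delta)$ for such $\psi$. The term with $\alpha$ has bounded variance. By \eqref{dsq} and \eqref{basic}, $\int|\hat\psi|^2D^2d\mm=o(1/\delta)$. Since $1-\re\T_x=\re(\ee_1)E/v+O(D^2)$, we get
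\[
\Var\iota_{2t}[\psi]=2\int|\hat\psi|^2(1-\re\T_x)\,d\mm=\pi^{-1}\zeta^2\re(\ee_1)\|\psi\|_2^2+o(1/\delta),
\]
and similarly for $\iota_{2t+1}$. Their covariance is $-\int|\hat\psi|^2(1-\T_x)(1-\T_{\kappa x})\,d\mm=o(1/\delta)$.
\end{proof}

The following estimate, proved in Section \ref{Box}, says that almost all of this variance survives conditioning on the boundary of a large box.

\begin{prop}\label{box}
Let $w=\lceil\ell^{2/3}\rceil$, and let $\mathcal F$ be generated by the height differences along the boundary of $[0,\ell]\times[0,2w]$. Set $R=\sum_{k=0}^{\ell-1}\sum_{t=0}^{w-1}r(k,t)$ and $U=R-\E[R\,|\,\mathcal F]$. Then $\E U^2=(\sigma^2+o(1))\ell w$ as $\ell\to\infty$.
\end{prop}

\begin{cor}\label{bg}
Let $r^{(j)}$ be the field $r$ of $\Sigma_j$. Let $f_j$ be translates of functions from a bounded subset of $C_c^\infty(\R^2)$. Then $\sum_jr^{(j)}\langle f_j\rangle\to0$ in $L^2$, uniformly over intervals of at most $C/\delta$ indices $j$.
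\end{cor}

\begin{proof}
Fix $\epsilon>0$ and a large $\ell$. Multiply $U$ by the indicator of a large finite set of boundary data, so that still $\E U^2\ge(\sigma^2-\epsilon^2)\ell w$. For each boundary datum, the box has finitely many fillings, and they are connected by moves changing one interior height. So every conditionally centered function is a sum of functions, each of which has mean zero given all heights but one interior height. Grouping these by the parity of the row gives $U=U^{\mathrm e}+U^{\mathrm o}$, with both terms bounded.

Tile the plane by translates of the box. Bond $0$ lies on their boundaries. Let $U\{f\}$ be $\delta^2$ times the sum of the translates of $U$, each weighted by the value of $f$ at the rescaled corner of its box. Define $U^{\mathrm e}\{f\}$ and $U^{\mathrm o}\{f\}$ likewise. The boxes are independent given their boundaries, so these three variables have norm $O(\delta)$. For the same reason, $\Var U\{f\}$ and $\Cov(r\langle f\rangle,U\{f\})$ both equal $\delta^2(\|f\|_2^2\,\E U^2/\ell w+o(1))$. Lemma \ref{rlem} then gives, for small $\delta$,
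\[
\|r\langle f\rangle-U\{f\}\|_2\le C\epsilon\delta .
\]

The even rows of $\Sigma_j$ have just been sampled from their conditional law given the odd rows and the heights at bond $0$. So the $U^{\mathrm e}\{f_j\}$, evaluated on $\Sigma_j$, are martingale differences in $j$. The future of the chain depends on $\Sigma_j$ only through its even rows and its heights at bond $0$. So the $U^{\mathrm o}\{f_j\}$ are backward martingale differences. Each of the two sums thus has norm $O(\delta^{1/2})$ for fixed $\epsilon$. The total has norm at most $C\epsilon+o(1)$.
\end{proof}

\subsection{Rigid Transport}

\begin{proof}[Proof of Theorem \ref{main} Assuming Proposition \ref{box}]
Let $H_j(k,t)$ be $h(k;(-t,t+j))$ minus its mean. Associate with it the point
\[
\Pi(k,t,j)=\ii k+t(\ee_1+\ee_2)+j\ee_2 .
\]
For $k=0$ this is $\Pi(z)$ at $z=(-t,t+j)$. Lemma \ref{var}, applied along the three coordinate directions, gives $\|H_j(k,t)\|_2^2\le C\log\delta^{-1}$ when all indices are $O(1/\delta)$.

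Row $2t+2$ of $\Sigma_j$ is row $2t+1$ of $\Sigma_{j+1}$. By the definition of $r$,
\[
H_j(k,t+1)=(1+\alpha\nabla_k+\beta\nabla_t)H_{j+1}(k,t)+r^{(j+1)}(k,t).
\]
Given $g\in C_c^\infty(\R^2)$, let $g_j(u,s)=g\big(u-\delta j\alpha,\,s+\delta j(1-\beta)\big)$. Summation by parts and Taylor expansion give
\[
H_j\langle g_j\rangle=H_{j+1}\langle g_{j+1}\rangle+r^{(j+1)}\langle g_j(\cdot,\cdot+\delta)\rangle+O\big(\delta^2\sqrt{\log\delta^{-1}}\big)
\]
in $L^2$. By Corollary \ref{bg}, uniformly for $|j|\le C/\delta$ and $g$ in a bounded set,
\begin{equation}\label{rigid}
\|H_j\langle g_j\rangle-H_0\langle g\rangle\|_2\to0 .
\end{equation}
The direction of this translation satisfies $\Pi(\alpha,\beta-1,1)=0$, by \eqref{ab}.

In the coordinates $(t,j)$, the variable in the theorem is $Y=\delta^2\sum_{t,j}f(\delta t,\delta j)H_j(0,t)$, with $\int f=0$. We now smooth it in $k$. Fix a smooth compactly supported probability density $\chi$, and let $\chi_M(k)$ be proportional to $\chi(k/M)$ with sum one. Let $Y_M$ be obtained from $Y$ by replacing $H_j(0,t)$ with $\sum_k\chi_M(k)H_j(k,t)$. For fixed $M$, the difference of these two is a stationary square integrable field in $(t,j)$. As $\int f=0$, the mean ergodic theorem gives $\|Y-Y_M\|_2\to0$.

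Next fix $\epsilon>0$ and set $\psi=\chi_M-\chi_{\epsilon/\delta}$, so that $|\hat\psi|\le C\min\{1,\epsilon|K|/\delta\}$ for small $\delta$. On good states $1-|\T_x\T_{\kappa x}|\ge cE$ and $1/E\le CE/K^2$. Summing the covariances over $t$ and using Lemma \ref{sum}, we get for each $j$ that
\[
\Var\Big(\delta\sum_{t,k}f(\delta t,\delta j)\psi(k)H_j(k,t)\Big)\le C\delta\int|\hat\psi|^2\frac{dK}{K^2}+C\|\nabla\psi\|_1^2\le C\epsilon+\frac C{M^2}.
\]
Letting $M\to\infty$ after $\delta\to0$, we conclude that $\limsup_{\delta\to0}\|Y-Y_{\epsilon/\delta}\|_2^2\le C\epsilon$.

Applying \eqref{rigid} to each layer of $Y_{\epsilon/\delta}$ gives $Y_{\epsilon/\delta}=H_0\langle f_\epsilon\rangle+o(1)$. Here $f_\epsilon$ is the projection of $\epsilon^{-1}\chi(u/\epsilon)f(s,s')$ to the plane $s'=0$, along the kernel of $\Pi$. It is smooth, compactly supported, and has integral zero. By Proposition \ref{gff}, $Y_{\epsilon/\delta}$ converges to a centered Gaussian. In the original coordinates, its variance is
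\[
-\frac{\zeta^2}{2\pi^2}\int f(z)f(z')\chi(u)\chi(u')\log\big|\Pi(z-z')+\ii\epsilon(u-u')\big|\,dz\,dz'\,du\,du' .
\]
Letting $\epsilon\to0$ proves the first part of the theorem.
\end{proof}

\section{Proof of Proposition \ref{box}}\label{Box}

We return to the ring, with $N$ much larger than $\ell$. Let $S=\sum_{k\in\Z/N\Z}\sum_{t=0}^{w-1}r(k,t)$. We will interpret $\E[S\,|\,\mathcal F]$ as the derivative of the logarithm of the law of the boundary data, under a deformation of the rapidities.

\subsection{Cutting the Ring}

Let $\mathsf M^{(m)}$ be the product of the matrices \eqref{mmat} over $m$ consecutive sites. Its trace is $T(x_2)T(x_1)$ on a ring of $m$ sites. The next lemma recovers its individual entries from such traces; it is an instance of injectivity for matrix products, in the sense of \cite{FNW}.

\begin{lem}\label{cut}
Suppose $x_1x_2\ne0$ and $x_1/x_2\notin\{q,q^{-1}\}$. Each entry of $\mathsf M^{(m)}$ is a linear combination of partial matrix elements $\langle a'|T(x_2)T(x_1)|a\rangle$ on a ring of $m+6$ sites, where $a,a'\in\{0,1,2\}^6$ are configurations of the six added sites. The coefficients do not depend on $m$ and are locally bounded in $(x_1,x_2)$.
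\end{lem}

\begin{proof}
Let $\mathcal V$ be the span of the scalar matrices $\langle m'|\mathsf M|m\rangle$ with $m,m'\le2$. It suffices to show that products of six elements of $\mathcal V$ span all $4\times4$ matrices. The space $\mathcal V$ contains the matrix units $E_{00,11}$ and $E_{11,00}$, and the coefficients $M_-$ and $M_+$ of $\bb$ and $\bb^*$ in \eqref{mmat}. The diagonal elements have the form $M_\infty-q^mM_*$, so $\mathcal V$ also contains $M_*=qx_2E_{10,01}+x_1E_{01,10}$ and a matrix $M_\infty$ fixing $e_{00}$ on both sides.

Multiply the row vector $e_{00}$ by $M_\infty^2$, $M_\infty E_{00,11}$, $M_\infty M_-$, and $M_-M_*$. Up to scalars we obtain $e_{00}$, $e_{11}$, $(0,x_1,x_2,0)$, and $(0,1,q,0)$, which form a basis. Likewise, two factors applied to the column vector $e_{00}$ give the basis $e_{00}$, $e_{11}$, $(0,1,1,0)$, $(0,qx_2,x_1,0)$. Since $E_{00,00}=E_{00,11}E_{11,00}$, the lemma follows.
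\end{proof}

\subsection{Information on the Boundary}

\begin{lem}\label{fisher}
Uniformly in large $N$, we have $\|\E[S\,|\,\mathcal F]\|_2\le Cw$.
\end{lem}

\begin{proof}
For small complex $\theta$, let $x_1=xe^{(1-\beta)\theta}$. Define $x_2$ near $\kappa x$ by $\mathsf s(x_1)+\mathsf s(x_2)=\mathsf s(x)+\mathsf s(\kappa x)$. It is holomorphic in $\theta$ and real for real $\theta$. By \eqref{sdef} and \eqref{ab}, $\partial_\theta\log x_2=-\beta$ at $\theta=0$. Fix a small $\theta_0>0$ such that $x_1/x_2\notin\{q,q^{-1}\}$ on the circle $|\theta|=\theta_0$.

A boundary datum $d=(a,a',\eta)$ consists of the configurations $a,a'$ of the sites $1,\ldots,\ell$ at times $0$ and $2w$, and the crossings $\eta$ of the bonds $0$ and $\ell$. Let $\pi_\theta(d)$ be its probability when the rapidities alternate between $x_1$ and $x_2$, extended holomorphically in $\theta$. Since $\Omega$ does not depend on $\theta$,
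\begin{equation}\label{score}
\E[S\,|\,d]=\partial_\theta\log\pi_\theta(d)\big|_{\theta=0}.
\end{equation}

Take $|\theta|=\theta_0$, and let $F,\mu$ come from Lemma \ref{admissible}. Write $\hat n$ for the particle number operator. By \eqref{holes} and \eqref{lp}, the normal operator $e^{m\bar F}T(x_2)T(x_1)e^{\mu\hat n}$, on a ring of any length $m$, has eigenvalues of modulus at most $Ce^{-c\mathcal E}$. By Lemma \ref{cut}, each entry of
\[
\widetilde{\mathsf M}^{(m)}=e^{m\bar F}\,\mathsf M^{(m)}e^{\mu\hat n}
\]
therefore has norm at most $C$. For $m=\ell$, Lemma \ref{count} shows that even its Schatten norm of order $2w$ is at most $C$. Moreover, \eqref{lp} is sharp for the reference state, so $|\Lambda_0(x_1)\Lambda_0(x_2)|\ge ce^{-N\bar F-\mu n_0}$.

Decompose $\Omega=\sum_a|a\rangle\otimes\Omega_a$, where $\sum_a\|\Omega_a\|^2=1$. Once $\eta$ is fixed, the evolution factors over the sites $1,\ldots,\ell$ and their complement. The two particle numbers add up to $n_0$ at all times. Hence
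\[
|\pi_\theta(a,a',\eta)|\le C^w\,|\langle a'|\mathcal K_\eta|a\rangle|\;\|\mathcal K'_\eta\|\;\|\Omega_a\|\,\|\Omega_{a'}\|,
\]
where $\mathcal K_\eta$ and $\mathcal K_\eta'$ are products of $w$ entries of $\widetilde{\mathsf M}^{(\ell)}$ and of $\widetilde{\mathsf M}^{(N-\ell)}$. By H\"older's inequality for Schatten norms, $\mathcal K_\eta$ has Hilbert--Schmidt norm at most $C^w$. Apply the Cauchy--Schwarz inequality in $(a,a')$, and sum over the $2^{4w}$ values of $\eta$. We obtain
\[
\Phi(\theta):=\log\sum_d|\pi_\theta(d)|\le Cw\qquad\text{for }|\theta|=\theta_0 .
\]

The function $\Phi$ is subharmonic and vanishes for real $\theta$. The maximum principle in the two half-disks gives $\Phi(\theta)\le Cw|\im\theta|$ for $|\theta|\le\theta_0/2$. So $\sum_d|\pi_\theta(d)|\le C$ for $|\theta|\le3/w$. Let $M(d)=\max_{|\theta|\le2/w}|\pi_\theta(d)|$. By the mean value inequality, $\sum_dM(d)\le C$.

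On $[-1/w,1/w]$, the function $\pi_\theta(d)$ is nonnegative, and its second derivative is at most $Cw^2M(d)$. Taylor expansion at $\theta=\pm w^{-1}(\pi_0(d)/M(d))^{1/2}$ gives Glaeser's inequality
\[
\big(\partial_\theta\pi_\theta(d)|_{\theta=0}\big)^2\le Cw^2M(d)\,\pi_0(d).
\]
Divide by $\pi_0(d)$, sum over $d$, and use \eqref{score}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{box}]
By translation invariance and \eqref{flux}, $\Cov(S,R)=\frac\ell N\Var S\to\sigma^2\ell w$ as $N\to\infty$. The variable $S-R$ does not depend on the heights inside the box, so $\Cov(S,U)=\E U^2$. By Lemmas \ref{fisher} and \ref{rlem},
\[
\big|\Cov(S,R)-\E U^2\big|=\big|\Cov\big(\E[S\,|\,\mathcal F],R\big)\big|\le Cw\sqrt{\ell w}=o(\ell w).
\]
Finally, $U$ is a bounded local function that does not depend on $N$. So the estimate passes to the process on the line.
\end{proof}

\end{document}
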